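\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Lip}{{\mathrm{Lip}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mar}{mar}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\allowdisplaybreaks \numberwithin{equation}{section}

\begin{document}

\title[Limit-Periodic Operators With Prescribed IDS]{Limit-Periodic Schr\"odinger Operators With Prescribed IDS}
\author{Claude}
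\date{Autonomous unpublished manuscript}

\begin{abstract}
We prescribe the integrated density of states of a limit-periodic Schr\"odinger operator exactly, without assuming large coupling. For a dense set of limit-periodic potentials, the spectrum has finitely many bands and the integrated density of states is a polynomial on each of them. Among H\"older densities on intervals, those coming from limit-periodic potentials contain an open dense subset of those coming from arbitrary stationary potentials. An example shows that the two classes are not equal.
\end{abstract}

\maketitle

\section{Introduction}

Our first result gives an exact formula for the density of states after an arbitrarily small perturbation of the potential.

\begin{theorem}\label{t.main}
Let $V$ be limit-periodic and let $\varepsilon>0$. There is a finite union $\Sigma$ of disjoint non-degenerate compact intervals, a single interval if $V$ is constant, with the following property. For every H\"older continuous $w:\Sigma\to[0,\infty)$ that is positive in the interior of $\Sigma$, there is a limit-periodic $\widetilde V$ with $\|\widetilde V-V\|_\infty<\varepsilon$ whose spectrum is $\Sigma$ and whose density of states measure is
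\[
w(E)P(E)\,dE,
\]
where $P$ is a positive polynomial on each component of $\Sigma$. The Lyapunov exponent of $\widetilde V$ is positive at every energy.
\end{theorem}

Taking $w=1$, or $w(E)=\exp\big(-\frac1{(E-a)(b-E)}\big)$ on each component $[a,b]$, we obtain the following statements about the integrated density of states (IDS).

\begin{coro}\label{c.main}
Each of the following holds for a dense set of limit-periodic potentials.
\begin{itemize}
\item[(a)] The spectrum has finitely many bands, and the IDS is a polynomial on each band.
\item[(b)] The spectrum has finitely many bands, and the IDS is $C^\infty$ on $\R$ and real-analytic away from the band edges.
\end{itemize}
\end{coro}

Damanik and Fillman \cite{DF19} found limit-periodic operators with a Lipschitz continuous IDS. Their examples come from P\"oschel's KAM theorem \cite{P83}. Like the related work of Craig \cite{C83}, that theorem prescribes the eigenvalues, and through them the IDS, but it requires large coupling. The strongest regularity result we know without this restriction is due to Avila and Damanik \cite{AD25}. Over any homeomorphism of a compact metric space with a non-atomic ergodic measure, they find a dense set of continuous sampling functions with finitely many bands, a $C^\infty$ IDS, and a smooth positive Lyapunov exponent. Their construction controls the IDS up to an error that is small in $C^\infty$, so it yields neither analyticity nor a prescribed function. For limit-periodic potentials we remove this error. The set of analyticity in Corollary~\ref{c.main}(b) is as large as possible, since the IDS is constant on exactly one side of a band edge.

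\medskip

To state our second result, we fix some notation. For bounded $V:\Z\to\R$, let
\[
[H_V\psi](n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)
\]
in $\ell^2(\Z)$. We write $\sigma(V)$ for its spectrum and $\|V\|$ for $\|V\|_\infty$. A \emph{stationary potential} is a uniformly bounded random sequence with a shift-invariant law, not necessarily ergodic. Its \emph{density of states measure} $\nu$ is given by
\[
\int g\,d\nu=\E\,\langle\delta_0,g(H_V)\delta_0\rangle ,
\]
and the IDS is the distribution function of $\nu$. Almost surely $\sigma(V)\subseteq\supp\nu$. A potential $V$ is \emph{limit-periodic} if it is a uniform limit of periodic ones. Haar measure on its hull makes it an ergodic potential, whose density of states measure and IDS we denote by $\nu_V$ and $k_V$. One has $\supp\nu_V=\sigma(V)$ and
\begin{equation}\label{e.ids}
k_U(E-\varepsilon)\le k_V(E)\le k_U(E+\varepsilon)\qquad\text{if }\|U-V\|\le\varepsilon .
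\end{equation}
The Thouless formula identifies the (averaged) Lyapunov exponent as
\begin{equation}\label{e.thouless}
L(E)=\int\log|E-x|\,d\nu(x)\ge0 .
\end{equation}
These facts, as well as Floquet theory and the Combes--Thomas estimate, can be found in \cite{DF22}.

Fix $0<\alpha<1$, and let $c^\alpha$ be the closure of the polynomials in $C^\alpha[0,1]$. It contains all H\"older functions of exponent greater than $\alpha$. Let $\cD$ be the set of probability densities $f$ that vanish outside some interval $[a,b]$, are positive on $(a,b)$, and are such that $F(x)=f(a+(b-a)x)$ belongs to $c^\alpha$. We give $\cD$ the topology induced by $(a,b,F)\in\R^2\times c^\alpha$. Put
\begin{align*}
\cK&=\{f\in\cD: f \text{ is the density of states of a stationary potential}\},\\
\cL&=\{f\in\cD: f \text{ is the density of states of a limit-periodic potential}\}.
\end{align*}
The most one could hope for is $\cL=\cK$. This fails, but only on a nowhere dense subset of $\cK$.

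\begin{theorem}\label{t.inverse}
{\rm (a)} The interior of $\cK$ in $\cD$ is contained in $\cL$.

{\rm (b)} This interior is dense in $\cK$.

{\rm (c)} Some $f\in\cK\cap C^\infty(\R)$ is not the density of states of any ergodic potential. In particular, $\cL\ne\cK$.
\end{theorem}

From \cite{AD25} we take the idea of smoothing the density of states by adding a random constant, imitating the randomness on long blocks, and iterating. The new ingredient corrects the resulting error exactly, with constants independent of the block length. We insert sparse impurities and tune them so that one eigenvalue stays fixed while the random constant smears out the rest of the spectrum. This places mass of order $1/\ell$ within distance $e^{-c\ell}$ of a chosen energy, and the side effect is uniformly Lipschitz.

Section~\ref{s.per} collects facts about periodic operators, and Section~\ref{s.pin} treats the impurities. Sections~\ref{s.cost} and~\ref{s.patch} set up and run the iteration. The theorems are proved in Sections~\ref{s.main} and~\ref{s.inverse}.

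\medskip

We add three remarks on the scope of these results.

(1) All periods in the construction may be taken from a given divisibility chain. Thus the results hold for continuous sampling functions over every odometer. Unlike \cite{AD25}, we do not treat other base dynamics.

(2) The case $V=0$ of Theorem~\ref{t.main} gives arbitrarily small limit-periodic potentials whose spectrum is an interval on which the IDS is a single polynomial.

(3) We do not decide which boundary points of $\cK$ lie in $\cL$. In particular, we leave open whether every \emph{ergodic} density of states in $\cD$ does.

\section{Four Lemmas on Periodic Operators}\label{s.per}

Fix integers $1=q_1<q_2<\cdots$, each dividing the next. A \emph{period} will always be one of the $q_j$, and $\cP$ denotes the space of potentials having such a period.

Let $U\in\cP$ have period $q$. Its discriminant $D$ is a monic polynomial of degree $q$, and $\sigma(U)=D^{-1}([-2,2])$ consists of $q$ Floquet bands. Each contains one zero of $D$ and has $\nu_U$-measure $1/q$. At a boundary point of $\sigma(U)$ we have $D=\pm2$ and $D'\ne0$. For $z\notin\sigma(U)$, define $\Lambda(z)$ by $\Lambda+\Lambda^{-1}=D$ and $|\Lambda|>1$. Then
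\begin{equation}\label{e.floquet}
\int\frac{d\nu_U(x)}{z-x}=\frac{\Lambda'}{q\Lambda}=\frac{D'}{q(\Lambda-\Lambda^{-1})},
\end{equation}
and $|\Lambda(z)|\ge e^{cq|\im z|}$ for $|\im z|\le2$, with an absolute constant $c>0$.

We call $U$ \emph{regular} if the map from $q$-periodic potentials to monic polynomials given by $U\mapsto D$ has non-zero Jacobian at $U$. The top-degree parts of the coefficients of $D$ are, up to sign, the elementary symmetric functions of $U(1),\dots,U(q)$. Hence the Jacobian is a non-zero polynomial, and regular potentials are dense in $\R^q$.

The first lemma shows that the density of states obeys no hidden linear constraints.

\begin{lemma}\label{l.unique}
Let $U\in\cP$ and $g\in C_c^\infty(\R)$. If $\int g\,d\nu_{U'}$ has the same value for all $U'\in\cP$ near $U$, then $g'=0$ on $\sigma(U)$.
\end{lemma}

\begin{proof}
For a large period $q$, choose a regular $q$-periodic $U_q$ with $\|U_q-U\|\le1/q$, and let $x$ be a zero of its discriminant $D$. There is a smooth curve of $q$-periodic potentials through $U_q$ with $\dot D=D/(z-x)$ at $U_q$. Then
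\[
\frac{\dot\Lambda}{\Lambda}=\frac{\dot D}{\Lambda-\Lambda^{-1}}=\frac1{z-x}+\frac2{(z-x)(\Lambda^2-1)} .
\]
The last term is $O(q^{-1}|\im z|^{-2})$. By \eqref{e.floquet} and Cauchy's estimate,
\[
q\,\frac{d}{dt}\int\frac{d\nu(y)}{z-y}=-\frac1{(z-x)^2}+O(q^{-1}|\im z|^{-3}),\qquad 0<|\im z|\le1 .
\]
We use the Helffer--Sj\"ostrand formula $g(y)=-\frac1\pi\int\bar\partial\tilde g(z)(z-y)^{-1}\,d^2z$, where $\tilde g$ is an extension of $g$ with compact support in $|\im z|\le1$ and $\bar\partial\tilde g=O(|\im z|^3)$; see \cite{D95}. Differentiation under the integral is allowed because the $t$-derivative of the resolvent is $O(|\im z|^{-2})$ along the curve. We obtain
\[
0=q\,\frac d{dt}\int g\,d\nu=-g'(x)+O(1/q),
\]
where the constant depends only on $g$. As $q\to\infty$, the normalized counting measure of the zeros $x$ converges to $\nu_U$, and the claim follows.
\end{proof}

Next is a version of IMS localization; compare \cite{CFKS87}.

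\begin{lemma}\label{l.ims}
Let $U$ be bounded. Suppose that on every set $I$ of $N$ consecutive sites, $U$ differs by at most $\eta$ from some bounded potential $U_I$. Then $\sigma(U)$ lies within distance $\eta+C/N$ of $\bigcup_I\sigma(U_I)$, with $C$ absolute.
\end{lemma}

\begin{proof}
Take a real unit vector $\phi\in\ell^2(\Z)$ supported on $N$ consecutive sites with $\|\phi(\cdot+1)-\phi\|_2=O(1/N)$, and let $\phi_j$ be its translates. For a unit vector $\psi$ we have $\sum_j\|\phi_j\psi\|^2=1$ and
\[
\Big(\sum_j\|(H_U-E)\phi_j\psi\|^2\Big)^{1/2}\le\|(H_U-E)\psi\|+O(1/N).
\]
So if $E\in\sigma(U)$, some non-zero $\phi_j\psi$ is an approximate eigenvector of some $H_{U_I}$ with relative error $\eta+O(1/N)$.
\end{proof}

Opening a gap by a small perturbation is a familiar device; see, for example, \cite{ABD09}. We need the size of the gap to be independent of the period.

\begin{lemma}\label{l.gap}
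Given $M,\eta>0$ and a finite set $\cE\subset\R$, there is $c>0$ such that for every $U\in\cP$ with $\|U\|\le M$ there is $W\in\cP$ with $\|W\|\le\eta$ and $\dist(\cE,\sigma(U+W))\ge c$.
\end{lemma}

\begin{proof}
We may assume $\cE=\{E\}$, since further energies can be treated in turn by perturbations much smaller than the gaps already opened.

Consider $n$ consecutive sites. Let $T_j$ be the transfer matrix of $U$ at energy $E$ across the first $j$ of them, and let $r_j$ be its second row. The rows of $T_j$ are $r_{j+1}$ and $r_j$, so $\max(|r_j|,|r_{j+1}|)\ge1$. The transfer matrix $T(W)$ of $U+W$ across all $n$ sites is affine in each $W(j)$. Its derivative in $W(j)$ at $W=0$ is $-T_nT_j^{-1}e_1r_j$, which has norm at least $|r_j|^2/\|T_n\|$ because $|T_j^{-1}e_1|=|r_j|$. Averaging the squared Hilbert--Schmidt norm over $W(j)=\pm\eta$ gives
\[
\max_{\|W\|\le\eta}\|T(W)\|_{\mathrm{HS}}^2\ge\eta^2\lfloor n/2\rfloor\,\|T(0)\|^{-2}.
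\]
Thus for each $B$ there is $n=n(B,\eta)$ such that the transfer matrix across any $n$ or more consecutive sites can be given norm at least $B$.

A two-site transfer matrix has the form $S=\left(\begin{smallmatrix}xy-1&-x\\ y&-1\end{smallmatrix}\right)$, and the four coefficients of this polynomial span all $2\times2$ matrices. By compactness there are $c_1,C_1>0$, depending only on $M,\eta,E$, such that for any unit vectors $u,v$, a perturbation of size at most $\eta$ at the two sites achieves $|v^TSu|\ge c_1$ and $\|S\|\le C_1$.

Divide a large period of $U$ into blocks of length between $n+2$ and $2n+4$. On all but the last two sites of the $j$th block, arrange that the transfer matrix is $A_j=B_ju_jv_j^T+O(1/B)$, with $B_j\ge B$ and unit vectors $u_j,v_j$. On the last two sites arrange $|v_{j+1}^TS_ju_j|\ge c_1$, with cyclic indices. Put $c_2=c_1/(4C_1)$ and $\mathcal C_j=\{\xi:|v_j^T\xi|\ge c_2|\xi|\}$. If $B$ is large in terms of $c_1,C_1$, then $S_jA_j$ maps each unit vector in $\mathcal C_j$ to a vector $\xi'$ with $|\xi'|\ge3$ and $|v_{j+1}^T\xi'|\ge2c_2|\xi'|$. The block lengths are bounded. Hence, at all energies within a fixed distance $c$ of $E$, the $j$th block still maps $\mathcal C_j$ into $\mathcal C_{j+1}$ and at least doubles lengths there. The monodromy matrix is therefore hyperbolic at these energies.
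\end{proof}

Finally, consider $U+t\delta_{n_0}$ with $U\in\cP$ and $t\neq0$. Let $\mu$ be the spectral measure of $\delta_{n_0}$ for this potential, and let $G(z)=\langle\delta_{n_0},(H_U-z)^{-1}\delta_{n_0}\rangle$. By Floquet theory, $H_{U+t\delta_{n_0}}$ has no eigenvalues in $\sigma(U)$. Its eigenvalues are the solutions $e\notin\sigma(U)$ of $G(e)=-1/t$. There is at most one in each component of $\R\setminus\sigma(U)$, so they form a finite set $\cE$. Since $\mu$ has Borel transform $G/(1+tG)$,
\begin{equation}\label{e.weight}
\mu(\{e\})=\frac1{t^2G'(e)}=\frac{de}{dt},\qquad e\in\cE .
\end{equation}
We call $(U,t,n_0)$ an \emph{impurity at $E$} if $E\in\cE$ and $\mu(\{x\})\ne\mu(\{E\})$ for all $x\ne E$.

\begin{lemma}\label{l.imp}
Let $U\in\cP$ and let $E_0$ be a boundary point of $\sigma(U)$. There are impurities $(U,t,n_0)$ at energies $e$ with $|t|+|e-E_0|$ arbitrarily small.
\end{lemma}

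\begin{proof}
By \eqref{e.floquet}, there is $n_0$ such that $|G(e)|\to\infty$ as $e\to E_0$ from the adjacent gap. Then $t=-1/G(e)\to0$. Restrict $t$ to a small interval of such values on which every gap contains an eigenvalue either for all $t$ or for none. The eigenvalues are analytic in $t$ there. If another eigenvalue $\tilde e$ had $d\tilde e/dt\equiv de/dt$, then $G(y+x)=G(y)$ on an interval, for some $x\ne0$. By analytic continuation $G$ would be periodic in the upper half-plane, contradicting $G(z)\sim-1/z$. By \eqref{e.weight}, all $t$ outside a discrete subset of the interval will do.
\end{proof}

\section{Pinning One Eigenvalue and Smearing the Rest}\label{s.pin}

This section contains the main estimate. The potential $Y$ below is arbitrary away from the impurities, apart from a bound and a gap condition. We write $\|v\|_\Lip$ for the sum of the supremum norm and the Lipschitz constant on $\R$.

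\begin{prop}\label{p.pin}
Let $(U,t,n_0)$ be an impurity at $E$ with set of eigenvalues $\cE$, and let $M,c_0,\eta>0$. There are $N,C,c>0$ and a compactly supported probability density $\rho$ such that the following holds for all $\ell\ge N$.

Let $Y\in\cP$ satisfy $\|Y\|\le M$ and $\dist(\cE,\sigma(Y))\ge c_0$. Let $\Gamma\subset\Z$ be a non-empty set with $\chi_\Gamma\in\cP$ whose points are at least $\ell$ apart, and suppose
\[
Y(n+i)=U(n_0+i)\qquad\text{for } n\in\Gamma,\ |i|\le N .
\]
Then there is a continuous family $Y_y\in\cP$, $y\in\supp\rho$, with $\|Y_y-Y-t\chi_\Gamma\|\le\eta$ and the following properties.
\begin{itemize}
\item[(a)] The set $\sigma(Y_y)$ consists of a non-empty \emph{cluster} within distance $e^{-c\ell}$ of $E$ and a \emph{remainder} within distance $\eta$ of $\sigma(Y)\cup\sigma(U)\cup(\cE\setminus\{E\})$.
\item[(b)] We have $\int\nu_{Y_y}\,\rho(y)\,dy=\lambda+v(x)\,dx$, where the contribution $\lambda$ of the clusters has mass at least $c$ times the density of $\Gamma$, and the contribution of the remainders satisfies $\|v\|_\Lip\le C$.
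\end{itemize}
\end{prop}

\begin{proof}
Decrease $c_0$ so that $\dist(\cE,\sigma(U))\ge c_0$ and $G(z)\ne0$ for $|z-E|\le c_0/2$. Let $\Pi$ be multiplication by $\chi_\Gamma$ and let $\mu_E=\mu(\{E\})$. Below, $o(1)$ refers to $N\to\infty$ and $y\to E$, and is uniform in $Y$, $\Gamma$ and $\ell$.

For continuous $\phi$ we have, in operator norm,
\begin{equation}\label{e.local}
\begin{split}
\Pi\phi(H_Y)\Pi&=\langle\delta_{n_0},\phi(H_U)\delta_{n_0}\rangle\,\Pi+o(1),\\
\Pi\phi(H_Y+t\Pi)\Pi&=\Big(\int\phi\,d\mu\Big)\Pi+o(1).
\end{split}
\end{equation}
Indeed, both identities are exact for polynomials of degree less than $N$. In particular, for $n\in\Gamma$ the function $G_n(z)=\langle\delta_n,(H_Y-z)^{-1}\delta_n\rangle$ equals $G(z)+o(1)$, uniformly on $|z-E|\le c_0/2$. For complex $y$ near $E$, put
\[
T(y)=-\sum_{n\in\Gamma}\frac{\delta_n}{G_n(y)},\qquad Y_y=Y+T(y)+E-y .
\]
These potentials are periodic, analytic in $y$, and real for real $y$. By \eqref{e.weight} and Cauchy's estimate, $T'(y)=\chi_\Gamma/\mu_E+o(1)$. Hence
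\begin{equation}\label{e.Yy}
Y_y=Y+t\chi_\Gamma+o(1),\qquad \im Y_y=(\im y)\big(\chi_\Gamma/\mu_E-1+o(1)\big).
\end{equation}

\emph{The cluster.} Let $y$ be real and let $x\in\sigma(Y_y)$ satisfy $|x-E|\le c_0/4$. Then $\zeta=x+y-E$ lies in $\sigma(Y+T(y))\setminus\sigma(Y)$, so the operator $T(y)^{-1}+\Pi(H_Y-\zeta)^{-1}\Pi$ on $\ell^2(\Gamma)$ is not invertible. Its diagonal entries $G_n(\zeta)-G_n(y)$ have modulus at least a constant times $|x-E|$, because $G_n'$ is bounded below in the gap. Its off-diagonal part is exponentially small in $\ell$ by the Combes--Thomas estimate. Therefore $|x-E|\le e^{-c\ell}<c_0/8$ if $N$ is large.

Choose a continuous $0\le\phi\le1$ with $\phi(E)=1$, supported in $|x-E|\le c_0/4$. By \eqref{e.local} and \eqref{e.Yy}, $\langle\delta_n,\phi(H_{Y_y})\delta_n\rangle\ge\mu_E/2$ for $n\in\Gamma$. So the cluster is non-empty and has the stated mass. By Lemma~\ref{l.ims}, $\sigma(Y_y)$ lies within $o(1)$ of $\sigma(Y)\cup\sigma(U)\cup\cE$. This proves (a).

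\emph{The remainder.} We use a positivity estimate on small spectral windows, in the manner of Mourre \cite{M81}. Fix $x$ with $|x-E|\ge c_0/8$. We claim that, for unit vectors $\psi$ with
\begin{equation}\label{e.approx}
\|(H_Y+t\Pi-x)\psi\|\le\eta_x,
\end{equation}
the number $\|\Pi\psi\|^2$ is as close to $\mu(\{x\})$ as we wish, provided $\eta_x$ is small and $N$ is large.

If $x\notin\cE$, choose a continuous $\phi$ equal to $1$ near $x$ with $\int\phi^2d\mu$ small. Then $\psi$ is close to $\phi(H_Y+t\Pi)\psi$, and $\|\Pi\phi(H_Y+t\Pi)\|^2=\int\phi^2d\mu+o(1)$ by \eqref{e.local}. If $x\in\cE$, then $\psi=-t(H_Y-x)^{-1}\Pi\psi+O(\eta_x)$. Taking norms and using \eqref{e.local}, we get
\[
1=t^2G'(x)\|\Pi\psi\|^2+O(\eta_x)+o(1).
\]
By \eqref{e.weight}, the claim holds in this case as well.

By the definition of an impurity, $s_x=\mu(\{x\})/\mu_E-1$ is non-zero. Let $y$ be near $E$ and $z$ near $x$, with $\im z>0$ and $s_x\im y\le0$. If a unit vector $\psi$ violates \eqref{e.approx}, then $\|(H_{Y_y}-z)\psi\|\ge\eta_x/2$. If it satisfies \eqref{e.approx}, then \eqref{e.Yy} and the claim give
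\[
-\im\langle\psi,(H_{Y_y}-z)\psi\rangle\ge\tfrac12|s_x||\im y|+\im z .
\]
The adjoint of $H_{Y_y}-z$ is its complex conjugate and so obeys the same lower bound in norm. Thus
\begin{equation}\label{e.res}
\|(H_{Y_y}-z)^{-1}\|\le\frac{C_x}{|\im y|+\im z}.
\end{equation}

All spectra in question lie in a fixed compact interval. Cover the part of it where $|x-E|\ge c_0/8$ by finitely many of the neighborhoods just found. Fix $N$ large and $r$ small so that all of the above holds for $|y-E|\le r$. Let $\rho$ be the normalization of $(r^2-(y-E)^2)^2$ on $[E-r,E+r]$. The Borel transform of $\int\nu_{Y_y}\rho(y)\,dy$ is
\[
F(z)=\int\operatorname{tr}(H_{Y_y}-z)^{-1}\rho(y)\,dy,
\]
where $\operatorname{tr}$ is the average of the diagonal entries over a period. For $z$ near $x$ with $\im z>0$, deform the path of integration to the half-circle $|y-E|=r$, $s_x\im y\le0$. On it the polynomial $\rho$ is $O(|\im y|^2)$. By \eqref{e.res}, $F$ and $F'$ are uniformly bounded for these $z$. So the averaged measure has a uniformly bounded and uniformly Lipschitz density on $|x-E|\ge c_0/8$. This density vanishes for $c_0/8\le|x-E|\le c_0/4$, and (b) follows.
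\end{proof}

\section{Bookkeeping with Step Functions}\label{s.cost}

In this section and the next, $\Sigma$ is a finite union of disjoint non-degenerate compact intervals $\Sigma_i$, with interior $O$. We also fix $V_*\in\cP$ and $R>0$. The \emph{margin} of $U\in\cP$ is
\[
\mar(U)=\min\big\{R-\|U-V_*\|,\ \dist(\sigma(U),\R\setminus\Sigma)\big\}.
\]
It is a $1$-Lipschitz function of $U$. We call $U$ \emph{admissible} if $\mar(U)>0$. Put $S_\theta U=U+\theta(V_*-U)$. Our standing assumption is that $V_*$ is admissible and that, for some $\gamma>0$,
\begin{equation}\label{e.shrink}
\mar(S_\theta U)\ge\gamma\theta\qquad\text{for all admissible }U\text{ and }0\le\theta\le1 .
\end{equation}
The admissible set is then connected, so by \eqref{e.ids} the numbers $\nu_U(\Sigma_i)$ are constant on it. A function $u$ on $\Sigma$ is \emph{balanced} if $\int_{\Sigma_i}u=\nu_{V_*}(\Sigma_i)\int u$ for all $i$.

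Let $\omega(t)=t\log(e\operatorname{diam}\Sigma/t)$, which is increasing on $(0,\operatorname{diam}\Sigma]$. The \emph{cost} of a function $u$ is
\[
|u|_*=\inf\Big\{\sum_{j=1}^\infty c_j\,\omega(|I_j|):u=\sum_{j=1}^\infty c_j\chi_{I_j}\text{ a.e.}\Big\},
\]
where $c_j\ge0$ and the $I_j\subseteq\Sigma$ are intervals. The cost is subadditive, positively homogeneous, and at least $\|u\|_1$. Note that $|u|_*<\infty$ forces $u\ge0$.

\begin{lemma}\label{l.cost}
Let $0<\beta\le1$. Suppose $0\le u\le A$ and $|u(x)-u(y)|\le A(|x-y|/|I|)^\beta$ on an interval $I\subseteq\Sigma$. Then $|u\chi_I|_*\le C_\beta A\,\omega(|I|)$. In particular, $|u|_*\le C\|u\|_{C^\beta(\Sigma)}$ for $u\ge0$.
\end{lemma}

\begin{proof}
Divide $I$ into $2^j$ equal parts, and let $u_j$ equal the infimum of $u$ on each part. Then $u=u_0+\sum_{j\ge1}(u_j-u_{j-1})$ on $I$, and $0\le u_j-u_{j-1}\le A2^{-(j-1)\beta}$. Now sum, using $2^j\omega(2^{-j}|I|)\le(1+j)\omega(|I|)$.
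\end{proof}

Let $\cS(V,\varepsilon)$ be the set of Lipschitz functions $s$ on $\R$ such that, for some $\kappa>0$, the measure $s(x)\,dx$ is a weak limit of finite non-negative combinations of measures $\nu_U$ with $\|U-V\|\le\varepsilon$ and $\mar(U)\ge\kappa$. We say that $u$ is \emph{attainable at $(V,\varepsilon)$} if
\[
\inf\{|u-s|_*:s\in\cS(V,\varepsilon)\}=0 .
\]
Both $\cS(V,\varepsilon)$ and the set of attainable functions are convex cones of balanced functions. If there are attainable $u_n$ with $|u-u_n|_*\to0$, then $u$ is attainable.

A \emph{target} is a H\"older continuous function $f$ on $\Sigma$ that is positive on $O$. Let $\Lip_c$ be the space of Lipschitz functions with compact support in $O$. We will work with three properties of a pair $(V,\varepsilon)$, the first of which refers to a balanced target $f$.
\begin{itemize}
\item[(A)] For every balanced $\phi\in\Lip_c$, the function $f+t\phi$ is attainable at $(V,\varepsilon)$ for all small $t\ge0$.
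\item[(B)] For every $E\in\Sigma$ there is $U\in\cP$ with $\|U-V\|<\varepsilon$, $\|U-V_*\|<R$ and $E\in\sigma(U)\subseteq O\cup\{E\}$.
\item[(C)] There are a compact $J\subset O$ and $K>0$ such that for every $u$ of finite cost there is $v\ge0$, supported in $J$, with $\|v\|_\Lip\le K|u|_*$ and $u+v$ attainable at $(V,\varepsilon)$.
\end{itemize}

Property (C) trades a rough error for a Lipschitz one. The next lemma shows that Lipschitz errors need only be corrected approximately. Let $\cV_J$ be the set of balanced $v\ge0$ supported in $J$ with $\|v\|_\Lip\le1$.

\begin{lemma}\label{l.close}
Assume {\rm (C)} at $(V,\varepsilon)$. Let $f$ be a balanced target and $a>0$. Suppose that for each $v\in\cV_J$ there is $s\in\cS(V,\varepsilon)$ with
\begin{equation}\label{e.close}
|f-av-s|_*\le\frac a{2K}.
\end{equation}
Then $f+u$ is attainable at $(V,\varepsilon)$ for every balanced $u$ with $|u|_*\le a/(2K)$. Moreover, {\rm (A)} holds at $(V,\varepsilon)$ for every balanced target $\tilde f$ with $|\tilde f-f|_*<a/(2K)$.
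\end{lemma}

\begin{proof}
Given $v\in\cV_J$, apply (C) to $f-av-s$. This gives $v'\ge0$, supported in $J$, such that $\|v'\|_\Lip\le1$ and $f-av+\frac a2v'$ is attainable. Then $v'$ is balanced, so $v'\in\cV_J$. Starting from any $v_0\in\cV_J$, put $v_{j+1}=v_j'$. We have
\[
f-\tfrac a2v_0=\sum_{j=0}^{n-1}2^{-j-1}\big(f-av_j+\tfrac a2v_{j+1}\big)+2^{-n}\big(f-\tfrac a2v_n\big).
\]
The last term is non-negative by \eqref{e.close}, and its cost tends to zero by Lemma~\ref{l.cost}. Hence $f-\frac a2v_0$ is attainable. For $u$ as in the statement, (C) provides $v_0\in\cV_J$ with $u+\frac a2v_0$ attainable. Adding the two proves the first claim.

Given a balanced $\phi\in\Lip_c$, choose $b>0$ with $b\tilde f+\phi\ge0$. This function has finite cost, and
\[
\frac{\tilde f+t\phi}{1-tb}=f+(\tilde f-f)+\frac{t}{1-tb}(b\tilde f+\phi).
\]
So the second claim follows from the first.
\end{proof}

For a target $f$ with H\"older exponent $\beta<1$, define a norm on $\Lip_c$ by $\|\phi\|_f=\sup_O|\phi/f|+\|\phi\|_{C^\beta}$. Lemma~\ref{l.cost} gives
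\begin{equation}\label{e.absorb}
|\eta f+\phi|_*\le C_f\,\eta\qquad\text{whenever }\|\phi\|_f\le\eta .
\end{equation}
Let $\cZ$ be the space of $\phi\in\Lip_c$ with $\int_{\Sigma_i}\phi=0$ for all $i$. We say that admissible potentials $U_1,\dots,U_m$ form a \emph{$\delta$-cover} if every $x\in O$ lies in $\sigma(U)$ for some admissible $U$ with $\min_i\|U-U_i\|<\delta$. To a $\delta$-cover we attach the convex set
\begin{equation}\label{e.Q}
Q=\Big\{s_1+\dots+s_m: s_i\in\cS(U_i,\delta),\ \int s_i=1\Big\}.
\end{equation}

\begin{lemma}\label{l.net}
Let $Q$ be as above, $f$ a target, and $\eta>0$. Let $\mathcal F\subset\cZ$ be bounded in $\|\cdot\|_\Lip$, with supports in a fixed compact subset of $O$. Then there are finitely many $d_j\in\R_+(Q-Q)$ such that every $\phi\in\mathcal F$ satisfies $\|\phi-d_j\|_f\le\eta$ for some $j$.
\end{lemma}

\begin{proof}
The family $\mathcal F$ is totally bounded in $\|\cdot\|_f$. So it suffices to show that the linear space $\R_+(Q-Q)$ is dense in $\cZ$. Consider a $\|\cdot\|_f$-continuous functional on $\Lip_c$ that vanishes on $Q-Q$. It defines a distribution $g$ on $O$.

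Let $U$ be admissible with $\|U-U_i\|<\delta$. If $\rho$ is a smooth probability density supported close to $0$ and $U'\in\cP$ is close to $U$, then $\nu_{U'}*\rho=\int\nu_{U'+y}\,\rho(y)\,dy$ belongs to $\cS(U_i,\delta)$. Hence $\int\langle g,\rho(\cdot-x)\rangle\,d\nu_{U'}(x)$ does not depend on $U'$. By Lemma~\ref{l.unique}, $\langle g',\rho(\cdot-x)\rangle=0$ for $x\in\sigma(U)$. Since $\rho$ is arbitrary, $g'=0$ near $\sigma(U)$.

By the covering property, $g$ is constant on each component of $O$. So the functional vanishes on the smooth elements of $\cZ$, and by mollification on all of $\cZ$. The Hahn--Banach theorem completes the proof.
\end{proof}

\section{Patchwork Potentials}\label{s.patch}

We first explain how to concatenate admissible potentials without creating spectrum outside $\Sigma$. Fix an admissible $V$ and $\varepsilon>0$, and let $\theta_0=\min\{1,4\varepsilon/\gamma\}$. For admissible $U$ with $\|U-V\|\le2\varepsilon$, let $\pi_\tau(U)$ run linearly from $U$ to $S_{\theta_0}U$ for $0\le\tau\le\frac12$, and then linearly to $S_{\theta_0}V$ for $\frac12\le\tau\le1$.

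Take such potentials $U_1,\dots,U_{m'}$, weights $p_i>0$ with sum $1$, and a large period $q$. Divide $[0,q)$ into consecutive blocks $B_i$ of length $p_iq+O(1)$. The \emph{patchwork} $[U_1,\dots,U_{m'}]_q$ is the $q$-periodic potential whose value at $n\in B_i$ is
\begin{equation}\label{e.patch}
\pi_{\tau(n)}(U_i)(n),\qquad \tau(n)=\max\big\{0,\,1-q^{-1/2}\dist(n,\Z\setminus B_i)\big\}.
\end{equation}

\begin{lemma}\label{l.patch}
There are $C_0>0$ and $0<c_1\le1$, depending only on $\gamma$ and $R$, such that for large $q$ the patchwork lies within $C_0\varepsilon$ of $V$ and has margin at least $c_1\min\{\varepsilon,\min_i\mar(U_i)\}$. Its density of states measure tends weakly to $\sum p_i\nu_{U_i}$ as $q\to\infty$. Changing each $U_i$ by at most $\delta$ changes the patchwork by at most $\delta$.
\end{lemma}

\begin{proof}
The path $\pi_\tau(U)$ is $1$-Lipschitz in $U$ and stays within $2\varepsilon+\theta_0R$ of $V$. On its first half,
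\[
\mar(S_\theta U)\ge\max\{\gamma\theta,\mar(U)-R\theta\}\ge\frac{\gamma}{\gamma+R}\mar(U).
\]
On its second half the margin is at least $\gamma\theta_0-2\varepsilon=2\varepsilon$ if $\theta_0<1$, and at least $\gamma\geq\gamma\mar(U)/R$ if $\theta_0=1$. All the paths have the same endpoint. Hence on any $\lfloor q^{1/4}\rfloor$ consecutive sites the patchwork is within $O(q^{-1/4})$ of a single $\pi_\tau(U_i)$, and Lemma~\ref{l.ims} gives the bound on the margin. The moments of the density of states converge because $\tau(n)=0$ outside $O(\sqrt q)$ sites per period.
\end{proof}

In the next proposition it is essential that $J$ and $K$ depend neither on $q$ nor on the additional potentials, whose margins may be very small.

\begin{prop}\label{p.correct}
Let $V$ be admissible, assume {\rm (B)} at $(V,\varepsilon)$, and let $0<\delta\le\min\{\varepsilon,R\}$. There is a $\delta$-cover $U_1,\dots,U_m$ within $\varepsilon$ of $V$ such that for each $p>0$ there are $J$ and $K$ with the following property.

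Take any further admissible $U_{m+1},\dots,U_{m'}$ within $\varepsilon$ of $V$ and any weights with $p_1,\dots,p_m\ge p$. Then for all large $q$, the patchwork $V'=[U_1,\dots,U_{m'}]_q$ satisfies {\rm (B)} and {\rm (C)} at $(V',3\delta)$, with these $J$ and $K$.
\end{prop}

\begin{proof}
\emph{Step 1: the cover.} Fix $E\in\Sigma$ and take $U^\circ$ from (B). If $E\in\partial\Sigma$, then $E_0=E$ is a boundary point of $\sigma(U^\circ)$. If $E\in O$, perturb $U^\circ$ slightly by Lemma~\ref{l.gap}, so that $\sigma(U^\circ)$ has a boundary point $E_0$ as close to $E$ as we like. Lemma~\ref{l.imp} gives an impurity $(U^\circ,t,n_0)$ at some $e$ close to $E_0$. Put $U=U^\circ+E-e$. Then $(U,t,n_0)$ is an impurity at $E$. Let $\cE$ be its set of eigenvalues. If the perturbations are small enough, then $U$ is admissible and
\[
\|U-V\|<\varepsilon,\qquad |t|<\delta,\qquad\|U-V_*\|+|t|<R,\qquad\cE\setminus\{E\}\subset O .
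\]
This is clear for $E\in O$. If $E$ is, say, a right endpoint of a component of $\Sigma$, then $e>E$, so the shift moves the spectrum to the left and into $O$. The other eigenvalues lie close to other boundary points of $\sigma(U^\circ)$, and these belong to $O$.

In both cases, for $x\in O$ near $E$, the potential $U^\circ+x-E_0$ is admissible, has $x$ in its spectrum, and is at distance less than $\delta$ from $U$. Choose $0<\kappa<\delta$ smaller than each of
\begin{gather*}
c_1\min\{\varepsilon,\gamma\delta/R,\mar(U)\},\qquad R-\|U-V_*\|-|t|,\\
\dist(\cE,\sigma(U)),\qquad\dist(\cE\setminus\{E\},\R\setminus\Sigma).
\end{gather*}
Take it also so small that $I_E=\Sigma\cap(E-\kappa/8,E+\kappa/8)$ is an interval and the preceding observation applies to all $x\in I_E\cap O$. Finitely many of the $I_E$ cover $\Sigma$. The corresponding potentials $U$ form our $\delta$-cover $U_1,\dots,U_m$. Let $J$ be the union of the corresponding sets $\{x:\dist(x,\R\setminus\Sigma)\ge\kappa/2\}$.

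\emph{Step 2: inserting impurities.} Fix one of these energies $E$, with $U=U_i$. From now on, constants do not depend on $U_{m+1},\dots,U_{m'}$ or on $q$, and depend on the weights only through $p$. Let $X$ be the patchwork obtained from $V'$ by replacing $U_j$ with $S_{\delta/R}U_j$ for all $j\ne i$. By \eqref{e.shrink} and Lemma~\ref{l.patch}, $\|X-V'\|\le\delta$ and $\mar(X)\ge\kappa$.

Lemma~\ref{l.gap} gives a constant $0<c_0\le\kappa/4$ and $W\in\cP$ with $\|W\|\le\kappa/8$ and $\dist(\cE,\sigma(X+W))\ge2c_0$. Let $Y=X$ on the middle third of $B_i$ and its translates by $q\Z$, and let $Y=X+W$ elsewhere. On any $\lfloor q^{1/4}\rfloor$ consecutive sites, $Y$ agrees either with $X+W$ or with a potential within $\kappa/8$ of $U$. By Lemma~\ref{l.ims}, $\dist(\cE,\sigma(Y))\ge c_0$ for large $q$. Also $\mar(Y)\ge7\kappa/8$.

Apply Proposition~\ref{p.pin} with $\eta=\kappa/8$ and $M=\|V_*\|+R$. For large $q$, the sites $n$ that are congruent to $n_0$ modulo the period of $U$, and for which $[n-N,n+N]$ lies in one of the middle thirds, have density bounded below. Given $\ell\ge N$, let $\Gamma$ be a maximal $\ell$-separated set of such sites modulo a large period. Its density is at least a constant times $1/\ell$. We obtain $Y_y$, $\lambda$ and $v$, with $\lambda(\R)\ge1/(C\ell)$. For $|x-E|\le\kappa/4$, the potential
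\[
Y_{y,x}=Y_y+x-E
\]
satisfies $\|Y_{y,x}-V'\|<3\delta$ and $\|Y_{y,x}-V_*\|\le R-\kappa/2$. Its spectrum consists of a cluster within $e^{-c\ell}$ of $x$ and a remainder in $J$.

Given $E'\in I_E$, take $\ell$ large and choose $x$ so that $E'$ belongs to the cluster. If $E'$ is a right or left endpoint of a component of $\Sigma$, make it the largest or smallest point of the cluster, respectively. This proves (B).

\emph{Step 3: property {\rm (C)}.} Let $I\subseteq I_E$ be an interval and let $r=\vartheta|I|$, where $0<\vartheta<1/8$. Let $\ell\ge N$ be minimal with $e^{-c\ell}\le r$, so that $|I|\ell\le C_\vartheta\,\omega(|I|)$. Let $b$ vanish where $\dist(\cdot,\R\setminus I)\le2r$, equal $1$ where this distance is at least $3r$, and be linear in between. Then
\[
s_I:=\frac1{\lambda(\R)}\iint\nu_{Y_{y,x}}\,b(x)\rho(y)\,dx\,dy=b*\hat\lambda+v_I .
\]
Here $\hat\lambda$ is a probability measure on $[-r,r]$, and $v_I\ge0$ is supported in $J$ with $\|v_I\|_\Lip\le C|I|\ell$. All potentials in the integral have margin at least $\min\{r,\kappa/2\}$, so $s_I\in\cS(V',3\delta)$. The function $u_I=\chi_I-b*\hat\lambda$ takes values in $[0,1]$. It is supported on two intervals of length $4r$ and is $1/r$-Lipschitz on each. By Lemma~\ref{l.cost},
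\[
|u_I|_*\le C\omega(4r)\le C\vartheta\log(1/\vartheta)\,\omega(|I|).
\]

Every interval in $\Sigma$ splits into a bounded number of intervals, each contained in one of the chosen $I_E$. Fixing $\vartheta$ small, we get for every interval $I\subseteq\Sigma$ a decomposition of the same kind,
\[
\chi_I+v_I=s_I+u_I,\qquad\|v_I\|_\Lip\le C\omega(|I|),\qquad|u_I|_*\le\tfrac18\omega(|I|).
\]
Now write $u=\sum c_j\chi_{I_j}$ with $\sum c_j\omega(|I_j|)\le2|u|_*$. Apply the decomposition to finitely many terms, chosen so that the others cost at most $|u|_*/4$. This gives $u+v_1=s_1+u_1$ with $\|v_1\|_\Lip\le2C|u|_*$ and $|u_1|_*\le|u|_*/2$. Repeat with $u_1$ in place of $u$, and so on. Then $\|\sum_jv_j\|_\Lip\le4C|u|_*$, and the cost of
\[
u+\sum_{j}v_j-\sum_{j\le n}s_j=u_n+\sum_{j>n}v_j
\]
tends to zero. This proves (C) with $K=4C$.
\end{proof}

We now come to the inductive step.

\begin{prop}\label{p.step}
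Let $f$ be a balanced target with $\int f=1$. Let $V$ be admissible and assume {\rm (A)} and {\rm (B)} at $(V,\varepsilon)$. For every $\varepsilon'>0$ there is an admissible $V'$ with $\|V'-V\|\le C_0\varepsilon$ such that {\rm (A)} and {\rm (B)} hold at $(V',\varepsilon')$.
\end{prop}

\begin{proof}
Put $\delta=\min\{\varepsilon,R,\varepsilon'/3\}$. Take $U_1,\dots,U_m$ from Proposition~\ref{p.correct} and define $Q$ by \eqref{e.Q}. Fix $s^0\in Q$. By (A), there is $p>0$ such that $f-2ps^0$ is attainable at $(V,\varepsilon)$. This $p$ determines $J$ and $K$. Choose $0<\eta\le1/2$ with
\[
(1+2|\Sigma|+2C_f)\,\eta\le\frac1{2K}.
\]
We will construct a patchwork $V'$ for which \eqref{e.close} holds.

\emph{Finitely many directions.} Write $f=f_1+u_1$ with $f_1\in\cS(V,\varepsilon)$ and $|u_1|_*\le\eta$. For $v\in\cV_J$, put
\[
m_v=\frac{\int v}{\int f_1}\in[0,2|\Sigma|],\qquad\phi_v=m_vf_1-v\in\cZ .
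\]
Lemma~\ref{l.net} gives $d_1,\dots,d_n$ approximating all the $\phi_v$ to within $\eta$ in $\|\cdot\|_f$. Each $d_j$ is a non-negative multiple of some $s_j^+-s_j^-$ with $s_j^\pm\in Q$. Let $\bar s$ be the average of the $s_j^-$, and put $s^*=(1-\tau)s^0+\tau\bar s$. For small $\tau>0$, the function
\[
f-ps^*=\tfrac12(f-2ps^0)+\tfrac12\big(f+2p\tau(s^0-\bar s)\big)
\]
is attainable at $(V,\varepsilon)$ by (A). Since $Q$ is convex, there is $\tau'>0$ with $s^*+\tau'd_j\in Q$ for all $j$. Fix $a>0$ with $a\le p\tau'/2$ and $a(2|\Sigma|+2\eta)\le1/2$. Then write
\[
f-ps^*=f_2+u_2,\qquad f_2\in\cS(V,\varepsilon),\qquad|u_2|_*\le a\eta .
\]
Put $d_0=0$ and $h_j=f_2+p(s^*+\tau'd_j)$ for $0\le j\le n$.

\emph{The patchwork.} Approximate $f_2$ weakly by a finite sum $\sum_{i>m}p_i'\nu_{U_i}$ of the same mass, with $\|U_i-V\|\le\varepsilon$. Let $V'=[U_1,\dots,U_{m'}]_q$, with weights proportional to $p,\dots,p,p'_{m+1},\dots,p'_{m'}$. These numbers have sum $1-\int u_2\le1$, so the first $m$ weights are at least $p$. By Proposition~\ref{p.correct}, (B) and (C) hold at $(V',\varepsilon')$ for large $q$.

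Each $s^*+\tau'd_j$ is a weak limit of convex combinations of sums $\sum_{i\le m}\nu_{\widetilde U_i}$ with $\|\widetilde U_i-U_i\|\le\delta$. By Lemma~\ref{l.patch}, we can therefore approximate each $h_j$ weakly, to any accuracy, by non-negative combinations of the density of states measures of patchworks
\[
[\widetilde U_1,\dots,\widetilde U_m,U_{m+1},\dots,U_{m'}]_q .
\]
These lie within $\delta$ of $V'$. By the definition of $\cS$ and Lemma~\ref{l.patch}, their margins are at least some $\kappa'>0$ that is independent of the accuracy.

We make the choices in the following order. First fix a smooth probability density $\rho$, supported within $\min\{\delta,\kappa'/2\}$ of $0$, with $\|h_j*\rho-h_j\|_f<a\eta$ for all $j$. Convolution with $\rho$ turns the weak approximations into $C^1$ approximations supported in a fixed compact subset of $O$. So we can then choose the $U_i$, the $\widetilde U_i$, and finally $q$, to obtain
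\[
h_j'\in\cS(V',\varepsilon'),\qquad\|h_j-h_j'\|_f\le a\eta,\qquad0\le j\le n .
\]

\emph{Verification of \eqref{e.close}.} Given $v\in\cV_J$, pick $j$ with $\|\phi_v-d_j\|_f\le\eta$, and put $b=1-am_v-2a\eta\in[\frac12,1]$. Since $a\le bp\tau'$, the function $h=bh_0+ad_j$ is $b$ times a convex combination of $h_0$ and $h_j$. Let $h'\in\cS(V',\varepsilon')$ be the same combination of $h_0'$ and $h_j'$. Then
\[
f-av-h'=bu_2+am_vu_1+\big[2a\eta f+a(\phi_v-d_j)+(h-h')\big].
\]
By \eqref{e.absorb}, the cost of the right-hand side is at most $a\eta(1+2|\Sigma|+2C_f)\le a/(2K)$. Lemma~\ref{l.close} now gives (A) at $(V',\varepsilon')$.
\end{proof}

\begin{coro}\label{c.realize}
Let $f$ be a balanced target with $\int f=1$, and assume {\rm (A)} and {\rm (B)} at $(V_*,R)$. Then $f$ is the density of states of some $\widetilde V\in\overline{\cP}$ with $\|\widetilde V-V_*\|\le R$ and everywhere positive Lyapunov exponent.
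\end{coro}

\begin{proof}
Let $V_0=V_*$ and $\varepsilon_n=2^{-n}R$. Proposition~\ref{p.step} gives admissible $V_n$ with $\|V_{n+1}-V_n\|\le C_0\varepsilon_n$ such that $f$ is attainable at $(V_n,\varepsilon_n)$. Let $\widetilde V=\lim V_n$. The measure $f\,dx$ is then a weak limit of convex combinations of $\nu_U$ with $U$ arbitrarily close to $\widetilde V$. By \eqref{e.ids}, it equals $\nu_{\widetilde V}$.

The inequality in \eqref{e.thouless} passes to weak limits by upper semicontinuity, so it holds for attainable functions. Given $E$, choose $\phi\in\cZ$ with $\int\log|E-x|\,\phi(x)\,dx<0$. Applying the inequality to $f+t\phi$ gives $L(E)>0$.
\end{proof}

It remains to find targets that satisfy (A).

\begin{lemma}\label{l.start}
Assume {\rm (B)} at $(V_*,R)$, and let $w$ be a balanced target. There are $s\in\cS(V_*,R)$ and $\eta,c>0$ such that $f_*=s+\eta w$ has the following properties at $(V_*,R)$. The function $f_*+u$ is attainable for all balanced $u$ with $|u|_*\le c$, and {\rm (A)} holds for all balanced targets $f$ with $|f-f_*|_*<c$.
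\end{lemma}

\begin{proof}
Every admissible potential lies within $R$ of $V_*$, so $\cS=\cS(V_*,R)$ contains every $\cS(V,\varepsilon)$. Hence Proposition~\ref{p.correct} gives (C) at $(V_*,R)$, together with a cover for which $Q\subset\cS$. Put $c=1/(2K)$ and $\eta=c/(1+C_w)$.

Fix $s^0\in\cS$ with integral $1$, and let $\phi_v=(\int v)s^0-v$ for $v\in\cV_J$. By Lemma~\ref{l.net}, there are finitely many $d_j=s_j^+-s_j^-$, with $s_j^\pm\in\cS$, approximating all the $\phi_v$ to within $\eta$ in $\|\cdot\|_w$. Put $s=|\Sigma|s^0+\sum_js_j^-$. Then $s'=s-(\int v)s^0+d_j$ belongs to $\cS$, and
\[
f_*-v-s'=\eta w+\phi_v-d_j .
\]
For a suitable $j$ this has cost at most $c$, by \eqref{e.absorb}. Apply Lemma~\ref{l.close} with $a=1$.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.main}

We choose $\Sigma$ to be a small neighborhood of the spectrum of a periodic approximant, and then check the hypotheses of Section~\ref{s.patch}.

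\begin{proof}[Proof of Theorem~\ref{t.main}]
Choose the periods so that $V\in\overline{\cP}$. Take a regular $V_*\in\cP$, of period $q$ and with discriminant $D$, such that $\|V_*-V\|<\varepsilon/2$. If $V$ is constant, take $V_*=V$ and $q=1$. Let $[a_i,b_i]$ be the components of $\sigma(V_*)$, and let $g\in(0,\infty]$ be the length of the shortest gap. Fix $0<R<\min\{\varepsilon/2,g/32\}$ and put
\[
\Sigma=\bigcup_i\,[a_i-R/2,\ b_i+R/2].
\]

We first verify \eqref{e.shrink} with $\gamma=R/8$. Let $U=V_*+W$ be admissible. For a common period and a fixed quasi-momentum, let $H_*+\tau W$, $0\le\tau\le1$, be the Floquet matrix of $V_*+\tau W$. Let $\lambda(\tau)$ be an analytic eigenvalue branch with unit eigenvector $\psi$. It stays in one interval $[a_i-R,b_i+R]$. For $x\in\sigma(V_*)$ we have $x-b_i\le4(x-\lambda)^2/g$. Since $\|(H_*-\lambda)\psi\|\le R$, it follows that $\langle\psi,H_*\psi\rangle\le b_i+R/8$. Therefore
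\[
\tau\lambda'(\tau)=\lambda-\langle\psi,H_*\psi\rangle\ge R/8\qquad\text{whenever }\lambda\ge b_i+R/4 .
\]
As $\lambda(1)<b_i+R/2$, we conclude that $\lambda(1-\theta)\le b_i+R/2-\theta R/8$. Left endpoints are treated in the same way. Since also $\|S_\theta U-V_*\|\le R-\theta R$, this proves \eqref{e.shrink}.

Next we verify (B) at $(V_*,R)$. For $E\in O$, add to $V_*$ a suitable constant of modulus less than $R/2$. For $E=b_i+R/2$, choose a polynomial $D_1$ of degree less than $q$ with $D_1(b_i)=0$ and $D_1(b_j)=D'(b_j)$ for $j\ne i$. By regularity, for small $t>0$ there is a potential near $V_*$ with discriminant $D+tD_1$. It keeps the edge $b_i$ and moves every other $b_j$ to the left. Adding $R/2$ to it gives the required potential. Left endpoints are again symmetric.

Multiplying $w$ by a positive constant on each component, we may assume that it is balanced. Take $s,\eta,c$ from Lemma~\ref{l.start}. Since $s$ has compact support in $O$, both $w$ and $s/w$ lie in $C^\beta(\Sigma)$ for some $\beta>0$. Let $\eta'>0$ be small. On each component, approximate $s/w+\eta+\eta'$ by a polynomial $P$, with $C^{\beta/2}$ error much smaller than $\eta'$. After adding constants that are also much smaller than $\eta'$, we may assume that $wP$ is balanced. Then $P>0$, and $wP-s-\eta w$ is non-negative with $C^{\beta/2}$ norm $O(\eta')$. By Lemma~\ref{l.cost}, its cost is less than $c$ for small $\eta'$. Thus $wP$ satisfies (A), and so do its positive multiples. Normalize and apply Corollary~\ref{c.realize}.
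\end{proof}

\section{Proof of Theorem~\ref{t.inverse}}\label{s.inverse}

Let $f\in\cK$ have support $\Sigma=[a,b]$. Since $f$ is bounded, it is not the equilibrium density of $\Sigma$. Hence \eqref{e.thouless} gives
\[
0\le\iint\log|x-y|\,f(x)f(y)\,dx\,dy<\log\frac{b-a}4,
\]
and so $b-a>4$. Take $V_*=(a+b)/2$ and $R=b-a$. A potential with spectrum in $\Sigma$ takes values in $\Sigma$, so it lies within $R/2$ of $V_*$. The functions $\max\sigma(U)$ and $-\min\sigma(U)$ are convex in $U$. This gives \eqref{e.shrink} with $\gamma=(b-a-4)/2$. Constant potentials give (B) at $(V_*,R)$, and all functions are balanced. In what follows, attainability refers to $(V_*,R)$.

We need two observations. First, an attainable function is a multiple of a stationary density of states. Indeed, the density of states measures of stationary potentials with values in $\Sigma$ form a weakly compact convex set.

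Second, if a stationary density of states measure $\nu$ has compact support in $(a,b)$, then $\nu*\rho\in\cS(V_*,R)$ for every smooth probability density $\rho$ supported close enough to $0$. To see this, take a sample $V$ of the potential and let $\tau(n)$ be as in \eqref{e.patch} for the single block $[0,q)$. Extend $V(n)+\tau(n)(V_*-V(n))$ periodically from $[0,q)$ to a potential $U_q$. By convexity and Lemma~\ref{l.ims}, the margin of $U_q$ is almost surely at least a fixed positive number for large $q$. Comparing moments shows that $\E\,\nu_{U_q}\to\nu$.

\begin{proof}[Proof of Theorem~\ref{t.inverse}(a)]
Let $f$ be an interior point of $\cK$. For $\phi\in\Lip_c$ and small $t$, the normalization of $f+t\phi$ is also an interior point, with the same support. To prove (A), it therefore suffices to show that every interior point $f$ with support $\Sigma$ is attainable.

Affine changes of variable act continuously on $c^\alpha$. So for small $\tau>0$, the normalization of $f_\tau=f\chi_{[a+\tau,b-\tau]}$ lies in $\cK$. Let $\rho_r$ be a standard mollifier supported in $[-r,r]$. If $r$ is small in terms of $\tau$, then $s=(1-\tau)f_\tau*\rho_r$ belongs to $\cS(V_*,R)$ and satisfies $s\le f$.

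We apply Lemma~\ref{l.cost} to $f-s$ on five intervals. On the two outer intervals of length $\tau-r$, it equals $f$ and costs $O(\omega(\tau))$. On the next two, of length $2r$, the function $s$ is $O(1/r)$-Lipschitz, so the cost is $O(\omega(2r))$. On the middle interval, $f-s=\tau f+(1-\tau)(f-f*\rho_r)$ has $C^{\alpha/2}$ norm $O(\tau)$ for small $r$. Thus $|f-s|_*$ can be made arbitrarily small. Corollary~\ref{c.realize} shows that $f\in\cL$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.inverse}(b)]
Let $f\in\cK$ have support $\Sigma=[a,b]$. Apply Lemma~\ref{l.start} with $w=\dist(\cdot,\R\setminus\Sigma)$. The resulting $f_*$, extended by zero, is Lipschitz on $\R$. Choose $t>0$ small, then $\eta'>0$ small in terms of $t$, and then $\tau>0$ small in terms of $\eta'$. Put $F=f+2tf_*$. Consider all functions $h$ of class $c^\alpha$ on an interval $[a',b']$, where $a-\tau<a'<a$ and $b<b'<b+\tau$, such that
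\[
\|h-F-\eta'\|_{C^\alpha(\Sigma)}<\eta'/2,\qquad\|h\|_{C^\alpha[a',b']}<\|F\|_{C^\alpha(\Sigma)}+1 .
\]
These functions are at least $\eta'/4$ on $[a',b']$, and their normalizations form an open subset of $\cD$. One of them is $F+\eta'$ extended by constants, whose normalization is as close to $f$ as we wish. It remains to show that each such $h$ is a multiple of a stationary density of states.

Let $\Sigma_-$ and $\Sigma_+$ be the translates of $\Sigma$ that begin at $a'$ and end at $b'$, respectively. Let $f_\pm$ be the corresponding translates of $f_*$, and put $u=h-f-tf_--tf_+$. On $\Sigma$ we have $u=h-F+t(2f_*-f_--f_+)$, which is positive and has $C^\alpha$ norm $O(\eta'+\tau^{1-\alpha})$. On $[a',a)$ and $(b,b']$, the function $u=h-O(\tau)$ is positive and has bounded $C^\alpha$ norm.

Cut $u$ at the midpoint of $\Sigma$ into $u_-+u_+$, with $u_\pm$ supported in $\Sigma_\pm$. After translation back to $\Sigma$, each piece has cost $O(\eta')$ by Lemma~\ref{l.cost}. By Lemma~\ref{l.start}, $f_\pm+u_\pm/t$ are translates of attainable functions. Translates and mixtures of stationary densities of states are again of this kind. Since $h=f+(tf_-+u_-)+(tf_++u_+)$, the proof is complete.
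\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.inverse}(c)]
Let $\nu_0$ be the density of states measure of the zero potential. Let $\rho$ be a smooth probability density that is positive exactly on $(-\varepsilon,\varepsilon)$. Then $f=\nu_0*\rho$ is smooth and lies in $\cK$, since it is the density of states of a random constant. We show that, for small $\varepsilon$, every stationary potential $V$ with this density of states is almost surely a constant sequence. If $V$ were ergodic, the constant would be deterministic. This is impossible, since $\supp f$ has length greater than $4$.

Killip and Simon \cite{KS03} proved that a potential on $\Z$ with spectrum in $[-2,2]$ vanishes identically. By translation and compactness in the product topology, it follows that $\|V\|\le B$ almost surely, where $B=B(\varepsilon)>0$ tends to zero with $\varepsilon$.

Let $2\xi$ be the first positive zero of the Bessel function $J_0$, and put
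\[
\Phi(z)=\E\,\langle\delta_0,e^{i\xi(H_0+zV)}\delta_0\rangle,\qquad A=\E\,|V(1)-V(0)|^2 .
\]
The function $\Phi$ is entire. Since $\int e^{i\xi x}\,d\nu_0(x)=J_0(2\xi)=0$, we have $\Phi(1)=0$.

Let $|z|\le1/B$ and $W=V-V(0)$, so that $\E\,W(n)^2\le n^2A$. Factor out $e^{i\xi zV(0)}$ and apply Duhamel's formula twice. The term of order zero vanishes, and we get
\[
\Phi(z)=z\sum_na_n\,\E\big[e^{i\xi zV(0)}W(n)\big]+O\Big(|z|^2\sum_ne^{-|n|}\,\E\,W(n)^2\Big),
\]
with constants $a_n=a_{-n}=O(e^{-|n|})$. By stationarity,
\[
\E\big[e^{i\xi zV(0)}(W(n)+W(-n))\big]=\E\big[(e^{i\xi zV(0)}-e^{i\xi zV(n)})W(n)\big]=O(|z|n^2A).
\]
Hence $|\Phi(z)|\le C|z|^2A$ for $|z|\le1/B$. Cauchy's estimate for $\Phi(z)/z^2$ now gives
\begin{equation}\label{e.cauchy}
|\Phi''(0)|=|\Phi''(0)-2\Phi(1)|\le CBA .
\end{equation}

On the other hand, write $\E[V(0)V(n)]=\int e^{in\theta}\,dm(\theta)$ with $m\ge0$. Then
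\begin{align*}
-\Phi''(0)&=\xi\int_0^\xi\sum_n\E[V(0)V(n)]\,\langle\delta_0,e^{isH_0}\delta_n\rangle\langle\delta_n,e^{i(\xi-s)H_0}\delta_0\rangle\,ds\\
&=\xi\int_0^\xi\!\!\int J_0\big(2|s+(\xi-s)e^{i\theta}|\big)\,dm(\theta)\,ds .
\end{align*}
We have $|s+(\xi-s)e^{i\theta}|^2=\xi^2-s(\xi-s)|1-e^{i\theta}|^2$. Also $J_0(2r)\ge c(\xi^2-r^2)$ for $0\le r\le\xi$, because $2\xi$ is the first zero of $J_0$ and is simple. Therefore
\[
-\Phi''(0)\ge c'\int|1-e^{i\theta}|^2\,dm(\theta)=c'A
\]
with an absolute constant $c'>0$. For small $\varepsilon$, this and \eqref{e.cauchy} force $A=0$, as claimed.
\end{proof}

\end{document}
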